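\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\Pone}{\mathbf P^1}
\newcommand{\Of}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\new}{\mathrm{new}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\begin{document}

\title{Infinitely Many Hecke Algebras of Level Eight are Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Maeda's conjecture, in its extension to level $8$, predicts that the newforms
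of large weight $k$ and given root number are all Galois conjugate. We prove
this for $k=2^r-4,\ 2^r-2$ with root number $+1$, and for $k=2^r+4,\ 2^r+6$
with root number $-1$, for every $r\ge 6$. We also show that there are at most
four Galois orbits in the weights $2^r$ and $2^r+2$. As far as we know, no
infinite family of cases of the conjecture was previously available at any level.
\end{abstract}

\section{Introduction.}

Let $N$ be a positive integer, let $k$ be even, and let $S_k(N)^{\new}$ be the
new subspace of the cusp forms of weight $k$ on $\Gamma_0(N)$. The group
$\Gal(\overline{\Q}/\Q)$ permutes the newforms in this space, and the size of
the orbit of a newform $F$ is the degree of its coefficient field $\Q(F)$.
When $N$ is fixed, the number of newforms grows linearly with $k$.
Computation suggests that the number of orbits does not grow at all.

\begin{conj}[Maeda \cite{HM}]\label{conj:maeda}
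The newforms of level $1$ and any given weight are Galois conjugate.
\end{conj}

(Maeda also predicts that the Galois group is the full symmetric group. We
shall only be concerned with transitivity.) At higher level the local types
and Atkin--Lehner signs separate the newforms into several Galois stable sets;
see \cite{DPT} and \cite[\S3]{Roberts}. The following extension was proposed on
the basis of extensive tables.

\begin{conj}[Tsaknias \cite{Ts}]\label{conj:tsaknias}
For fixed $N$, the number of Galois orbits of newforms in $S_k(N)^{\new}$ is
bounded, and the number of orbits without complex multiplication is constant
for large $k$. For $N=8$ the constant is $2$, with one orbit for each root number.
\end{conj}

Conjecture~\ref{conj:maeda} has been verified for $k\le 14000$ by Ghitza and
McAndrew \cite{GM}. The theorems in the subject are mainly of two kinds.
Those of James--Ono \cite{JO}, Baba--Murty \cite{BM} and Koo--Stein--Wiese
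\cite{KSW} work in a single weight, and deduce the irreducibility of many Hecke
polynomials from the existence of one large orbit. Those of Serre \cite{Serre},
Murty--Sinha \cite{MS}, Lipnowski--Schaeffer \cite{LS} and
Bettin--Perret-Gentil--Radziwi{\l}{\l} \cite{BPR} produce coefficient fields of
large degree unconditionally, but do so by increasing the level. At a fixed
level we know of no earlier lower bound for the degree which is a positive power
of $k$, even along a subsequence of weights.

In this paper we fix the level to be $8$, and prove the predicted
irreducibility for infinitely many of the spaces in question.

\section{Results}

Let $S_k^{\pm}$ be the $\Q$-vector space of forms with rational coefficients in
the span of the newforms of level $8$, weight $k\ge4$ and root number $\pm1$.
We shall see that
$$\dim S_k^+=\lfloor (k+4)/8\rfloor,\qquad \dim S_k^-=\lfloor k/8\rfloor .$$
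Our results apply whenever the dimension is a power of $2$ and at least $8$.

\begin{theorem}\label{theorem:maeda}
Let $r\ge6$. In each of the four spaces
$$S^+_{2^r-4},\qquad S^+_{2^r-2},\qquad S^-_{2^r+4},\qquad S^-_{2^r+6},$$
the newforms make up a single Galois orbit. Their coefficient field has degree
$2^{r-3}$, and has exactly one prime above $2$.
\end{theorem}

\begin{theorem}\label{theorem:four}
Let $r\ge 6$, and let $k=2^r$ or $2^r+2$. Every newform of level $8$ and weight
$k$ has a coefficient field of degree $2^{r-3}$ or $2^{r-4}$. In particular,
$S_k(8)^{\new}$ contains at most four Galois orbits of newforms.
\end{theorem}

Thus coefficient fields of fixed level do attain degrees proportional to the
weight, and the number of orbits does not tend to infinity. We stress that
Conjecture~\ref{conj:tsaknias} itself remains open for $N=8$. Our weights are
sparse, Theorem~\ref{theorem:maeda} treats one root number in each weight, and
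Theorem~\ref{theorem:four} misses the expected count by a factor of at most two.
We prove nothing at level $1$.

An inner twist of a newform of level $8$ would be by a quadratic character
unramified outside $2$, and a nontrivial twist of this kind has level $16$ or
$64$. So these forms have neither complex multiplication nor inner twists. For
such a form, $a_\ell(F)$ generates $\Q(F)$ for a set of primes $\ell$ of density
one \cite{KSW}. This gives:

\begin{cor}
On each space in Theorem~\ref{theorem:maeda}, the characteristic polynomial of
$T_\ell$ is irreducible over $\Q$ for a set of primes $\ell$ of density one.
\end{cor}

Both theorems are proved over $\Q_2$. This may be compared with Buzzard's
question \cite{Buzzard} of whether coefficient fields of fixed level have bounded
local degree at a prime \emph{not} dividing the level. Fix an embedding
$\overline{\Q}\subset\C_2$. Let $\Of$ be the ring of integers of $\C_2$, and
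normalise the valuation by $\ord(2)=1$. We deduce the two theorems from the
following statement.

\begin{theorem}\label{theorem:main}
Suppose that $S=S_k^{\pm}$ has dimension $d\ge8$, a power of $2$. There exist a
totally ramified extension $K/\Q_2$ of degree $12$, an element $X\in K$ with
$\ord(X)=-1/12$, and an endomorphism $\cL$ of $S\otimes K$ commuting with $T_\ell$
for all odd primes $\ell$, such that each eigenvalue $z$ of $\cL$ has the
following property.
\begin{enumerate}
\item If $k\equiv4,6 \bmod 8$, then $z^{d/2}\equiv\omega X^4+\omega^2X \bmod\Of$
for a primitive cube root of unity $\omega$.
\item If $k\equiv0,2\bmod 8$, then $\ord(z)=-1/(6d)$.
\end{enumerate}
\end{theorem}

The operator $\cL$ is the ratio of two Hecke equivariant period pairings. In
this respect it is modelled on the $\cL$-invariants of Teitelbaum \cite{Tei} and
Coleman \cite{Coleman}, which are defined when $p$ exactly divides the level.
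Our pairings come from the de Rham cohomology of a supersingular elliptic curve
in characteristic $2$. The presence of such curves in the stable reduction at
level $8$ is known from the work of Imai and Tsushima \cite{IT}, although we
shall construct what we need directly.

\section{Newforms on a supersingular disc}

To prove irreducibility in the manner of Eisenstein, one needs an element of the
coefficient field whose valuation has a large denominator. We do not know how to
extract such an element from the matrix of a Hecke operator. However, the Hecke
correspondences move the points of a certain supersingular disc only slightly,
and so act by signs on its cohomology with coefficients in a quadratic local
system. Periods on this disc therefore give further operators which commute with
the Hecke algebra, and whose matrices are much easier to describe.

\medskip

Fix $k$ and the root number $(-1)^b$, with $b\in\{0,1\}$, and let $S$ be the
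corresponding space. Define integers $d$ and $a$, and numbers $h,A,B$, by
$$k=8d-4+2a+4b,\quad 0\le a\le3,\qquad h=\frac k2,\quad A=\frac{3h-a}4,\quad
B=\frac{h-b}2 .$$
Then $A,B\in\frac12\Z$ and $A+B=h+d-\frac12$.

The function $u=64\Delta(2\tau)/\Delta(\tau)$ is a coordinate on $X_0(2)$, with
$j=64(1+4u)^3/u$. Its square root $\sqrt u=8\eta(2\tau)^{12}/\eta(\tau)^{12}$
changes sign under $\tau\mapsto\tau+1$ and is inverted by $\tau\mapsto-1/(2\tau)$.
These two transformations generate a triangle group of signature $(4,2,\infty)$,
and
$$x=-(u+1)^2/u,\qquad x+4=-(u-1)^2/u$$
defines a coordinate on the quotient $X_0^+(2)$. The elliptic points of orders
$4$ and $2$ are $x=0$ and $x=-4$, and the cusp is $x=\infty$. Put
$$f_0=x^{-A}(x+4)^{-B}\,dx^h .$$
This is $\sqrt u$ times a rational $h$-differential on $X_0(2)$.

\begin{lemma}\label{lemma:forms}
After multiplication by a nonzero constant, the map
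$F\mapsto F(\tau/2)\,d\tau^h$ identifies $S$ with
$\{P(x)f_0 : P\in\Q[x],\ \deg P<d\}$.
\end{lemma}

\begin{proof}
The even Fourier coefficients of a newform of level $8$ vanish \cite{AL}. Hence
$f=F(\tau/2)d\tau^h$ changes sign under $\tau\mapsto\tau+1$. Under
$\tau\mapsto-1/(2\tau)$ it is multiplied by the Fricke eigenvalue
$(-1)^{h-b}=(-1)^{2B}$. The differential $f_0$ transforms in the same way, so
$P=f/f_0$ is a rational function of $x$. On the upper half-plane $f_0$ vanishes
only above $x=0$ and $x=-4$, to orders $a<4$ and $b<2$. So $P$ is a polynomial.
Cuspidality says that $\deg P<A+B-h=d-\frac12$.

We have shown that $\dim S\le d$. The values of $d$ for the two root numbers add
up to $\lfloor k/4\rfloor$. The spaces of cusp forms of levels $8,4,2$ have
dimensions $k-3$, $k/2-2$, $\lfloor k/4\rfloor-1$, so $S_k(8)^{\new}$ also has
dimension $\lfloor k/4\rfloor$. Thus equality holds. The rational structures
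agree because $x$, and $f_0$ up to a constant, have rational $q$-expansions.
\end{proof}

Let $E_0$ be a supersingular elliptic curve over $\F_2$. Its geometric
endomorphism ring $\cR$ is the Hurwitz order, and
$\cR^\times/\{\pm1\}\cong A_4$ maps isomorphically to $(\cR/2\cR)^\times$. In the
deformation disc of $E_0$ over $\C_2$, let $\cC$ be the circle on which the Hasse
invariant has valuation $1/2$, or equivalently $\ord(j)=6$. We use two facts
about it.

\begin{enumerate}
\item[(i)] A curve in $\cC$ has a canonical subgroup of order $2$, and the
quotient by it again has Hasse invariant of valuation $1/2$
\cite[Thms.~3.1, 3.10.7]{Katz}. Consequently every nonzero element of $\cR$ acts on
$\cC$, by lifting isogenies.
\item[(ii)] The period map, which records the Hodge line in a horizontal
trivialisation of de Rham cohomology, is an equivariant open immersion
$\cC\to\Pone$ \cite[Prop.~23.5, Cor.~23.15]{GH}, \cite{HG}. There is a coordinate $W$
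in which the image is $|W|=1$, a uniformiser of $\cR\otimes\Z_2$ acts by
$W\mapsto1/W$, and the units act by the matrices
$\left(\begin{smallmatrix}\alpha&\sqrt2\beta\\ \sqrt2\bar\beta&\bar\alpha\end{smallmatrix}\right)$
with $\alpha\in\Z_2[\omega]^\times$ and $\beta\in\Z_2[\omega]$.
\end{enumerate}
In particular, on $\cC$ we have
\begin{equation}\label{eqn:move}
|\gamma W-W|\le|2|^{1/2}\ \text{ for $\gamma$ in the four-group of $A_4$},\qquad
|\gamma W-W|\le|2|\ \text{ for }\gamma\in1+2\cR .
\end{equation}

The canonical subgroup makes $u$ a function on $\cC$. The three values of $u$
above a point with $\ord(j)=6$ have valuations $0,-3,-3$. By (i), both $u$ and
$1/u$ lie above such points, so $|u|=1$ on $\cC$. It follows that $u$ identifies
$\cC/A_4$ with the circle $|u|=1$. The element $1+i\in\cR$ lifts $u\mapsto1/u$,
and together with $A_4$ it generates a group $G\cong S_4$. Thus $x$ identifies
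$\cC/G$ with the disc $|x|\le1$.

The group $G$ acts on the residue discs of $\cC$ through the six maps
$W\mapsto\omega^nW^{\pm1}$. Let $\cD$ be the unique residue disc preserved by
$1+i$. Its stabiliser $G_0$ is dihedral of order $8$. A point above $x=0$ is fixed
by a conjugate of $1+i$, and so lies in a translate of $\cD$. Hence $x$
identifies $\cD/G_0$ with the disc $|x|<1$.

The same quotient is also a subset of $\Pone/G_0$. The map $\Pone\to\Pone/G_0$ has
three branch points, of orders $4,2,2$. Exactly two of them lie in $\cD/G_0$,
namely $x=0$ and $x=-4$. Let $\sigma$ be the coordinate on $\Pone/G_0$ which takes
the values $0$ and $-4$ at these two, and has its pole at the third.

\begin{lemma}\label{lemma:series}
We have $x\in\Z_2[[\sigma]]$ and $x\equiv\sigma+\sigma^2 \bmod (2,\sigma^3)$.
\end{lemma}

\begin{proof}
The function $\sigma/x$ has no zeros on $|x|<1$ and equals $1$ at $x=-4$. So
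$\sigma=cx(1+c_1x+c_2x^2+\cdots)$ with $c\in\Of^\times$ and $c_n\in\Of$. The
deformation space, the period map and the function $x$ are defined over $\Q_2$.
An element of $\Gal(\overline{\Q}_2/\Q_2)$ therefore carries this series to the
series constructed from another of the three discs above $|x|<1$. These discs
are permuted transitively by $G$, which fixes $x$ and acts projectively on
$\Pone$, so they all give the same series. Hence $\sigma\in\Z_2[[x]]$.

Consider a triangle map $s(x)$ with angles $\pi/4,\pi/2,\pi\kappa$ at
$0,-4,\infty$, normalised so that $s^4$ is a local parameter at $0$. The
classical formula for its Schwarzian derivative gives
$$\{s,x\}=\frac{15}{32x^2}-\frac{11+16\kappa^2}{128x}+O(1),\qquad\text{so}\qquad
s^4=\mathrm{const}\cdot\Bigl(x-\frac{11+16\kappa^2}{120}x^2+\cdots\Bigr).$$
As a function of $x$, the coordinate $W$ is a ratio of solutions of the
Picard--Fuchs equation, and has the same Schwarzian as $\tau$; this is the case
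$\kappa=0$. As a function of $\sigma$ it is the case $\kappa=1/2$. Therefore
$$\sigma-\tfrac18\sigma^2\equiv c\bigl(x-\tfrac{11}{120}x^2\bigr)\bmod x^3,$$
that is, $15c=11+120c_1$. Thus $c\equiv5\bmod8$. Evaluating $\sigma/x$ at $-4$
gives $c(1-4c_1)\equiv1\bmod 8$, so $c_1$ is odd. Now invert the series.
\end{proof}

By an \emph{odd} function or differential on $\cD$ we mean $\sqrt u$ times an
analytic one. An odd differential is \emph{exact} if it is the differential of
an odd function. Let $V$ be the space of holomorphic $(1-h)$-differentials on
$\Pone$. We regard elements of $S$ as $h$-differentials by
Lemma~\ref{lemma:forms}. Then for $f\in S$ and $v\in V$, the product $fv$ is an
odd differential on $\cD$.

\begin{lemma}\label{lemma:hecke}
For each odd prime $\ell$ there is an endomorphism $T'_\ell$ of $V$ such that
$(T_\ell f)v-f(T'_\ell v)$ is exact for all $f\in S$ and $v\in V$.
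\end{lemma}

\begin{proof}
Fix $W\in\cD$. The function $u-u(W)$ on $\cC$ is bounded by $1$ and vanishes on
the orbit of $W$ under the four-group, counted with multiplicity. By
\eqref{eqn:move}, it follows that $|u(W')-u(W)|<|4|$ whenever
$|W'-W|<|2|^{1/2}$. So the binomial series for $\sqrt{u(W')/u(W)}$ converges on
that region.

Let $\gamma\in1+2\cR$. By \eqref{eqn:move} it preserves $\cD$, and we may use
this series to define $\gamma^*\sqrt u$. For an odd differential
$\eta=\sqrt u\,\phi\,dW$ we then have
$$\gamma^*\eta-\eta=d(\sqrt u\,\psi),\qquad
\psi(W)=\int_W^{\gamma W}\sqrt{u(W')/u(W)}\;\phi(W')\,dW'.$$
Here the integral is computed term by term from the Taylor series in $W'-W$. It
converges to an analytic function on $\cD$ since $|\gamma W-W|<|2|^{1/2}$.

On $h$-differentials, $T_\ell$ is $\ell^{h-1}$ times the sum of the pull-backs
along the $\ell+1$ isogenies of degree $\ell$. The factor $\sqrt u$ is transported
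by means of $\sqrt{u}(\ell\tau)/\sqrt u(\tau)$, which is a rational function on
$X_0(2\ell)$. These isogenies preserve canonical subgroups, and $E_0$ is the only
supersingular curve over $\overline{\F}_2$. So over $\cC$ they are given by
$\ell+1$ elements $\gamma\in\cR$ of norm $\ell$. Each is determined up to a unit,
and may therefore be taken in $1+2\cR$. On the connected space $\cD$, the two
ways of transporting $\sqrt u$ differ by a constant sign. Thus
$T_\ell f=\ell^{h-1}\sum\pm\gamma^*f$ on $\cD$, with signs independent of $f$.
Since $(\gamma^*f)v=\gamma^*(f\cdot(\gamma^{-1})^*v)$, we may take
$T'_\ell=\ell^{h-1}\sum\pm(\gamma^{-1})^*$.
\end{proof}

We shall use only one isotypic part of $V$. Let $e_1=-1$ if $a\le1$ and $e_1=1$
otherwise, and let $e_2=2b-1$. All the ramification indices of $\sigma$ above
$0,-4,\infty$ are even, so $\sqrt\sigma$ and $\sqrt{\sigma+4}$ are rational
functions on $\Pone$. Put
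$$v_0=\sigma^{A+e_1/2}(\sigma+4)^{B+e_2/2}\,d\sigma^{1-h}.$$
This is an eigenvector for $G_0$. Its order is $3-a+2e_1\in\{0,1,2,3\}$ above
$\sigma=0$, is $b$ above $\sigma=-4$, and is $2d-2$ or $2d-1$ above
$\sigma=\infty$. Hence the eigenspace of $V$ containing it is
$$V_0=\{Q(\sigma)v_0:\deg Q<d\}.$$
Write $f_0v_0=w\,d\sigma$. Then
\begin{equation}\label{eqn:w}
w^2=\sigma^{e_1}(\sigma+4)^{e_2}g(\sigma),\qquad
g=\Bigl(\frac{dx}{d\sigma}\Bigr)^{2h}\Bigl(\frac\sigma x\Bigr)^{2A}
\Bigl(\frac{\sigma+4}{x+4}\Bigr)^{2B}.
\end{equation}
Since $2A+2B$ is odd, Lemma~\ref{lemma:series} shows that $g\in\Z_2[[\sigma]]$ and
$g\equiv1+\sigma\bmod(2,\sigma^2)$. Set $m=(e_1+e_2)/2$. Then $m=\pm1$ if
$k\equiv4,6\bmod 8$, and $m=0$ if $k\equiv0,2\bmod8$.

\medskip

We next find a smaller disc, with coordinate $y$, on which $w\,d\sigma$ is close
to a constant multiple of the elliptic differential $dy/\sqrt{1+4y^3}$. To
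record the errors, let $\cI$ be the set of series $\sum_{n\ge1}c_ny^n$ such that
\begin{equation}\label{eqn:small}
\ord(c_n)\ge\max(\nu_n/3,\ n/8),\qquad
(\nu_1,\nu_2,\dots)=(2,3,4,5,5,6,6,6,\dots).
\end{equation}
We have $\nu_{n+n'}\le\nu_n+\nu_{n'}$ and $\nu_{n+1}\le\nu_n+1$. So $\cI$ is closed
under products, and is a module over $\Of[[\epsilon y]]$ whenever
$\ord(\epsilon)=1/3$.

\begin{lemma}\label{lemma:disc}
There are a totally ramified extension $K/\Q_2$ of degree $12$ and elements
$\pi,\epsilon,\mu\in K$, of valuations $1/4,\,1/3,\,5/6$, with the following
properties. First,
\begin{equation}\label{eqn:pi}
\pi^4\equiv\epsilon^3\equiv 2/(1+\pi)\bmod4 .
\end{equation}
Secondly, in the coordinate $y$ defined by $\sigma=2(1+\pi)(1+\epsilon y)$,
$$w^2=\mathrm{const}\cdot\frac{U(y)^2}{1+4y^3},\qquad\text{where }
U\in K[[y]]\text{ and }U\in(1+\epsilon y)^m+\cI .$$
If $m=0$, then moreover $U\equiv1+\mu y\bmod\mu\epsilon$.
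\end{lemma}

\begin{proof}
Put $\sigma=2t$. By \eqref{eqn:w}, $w^2$ is a constant multiple of
$t^{2m-2}\,\Xi(t)$, where
$$\Xi=t^2(1+2/t)^{e_2}g(2t)/g(0)\in\Z_2\langle t,t^{-1}\rangle,\qquad
\Xi\equiv t^2+2t+2t^3\bmod4 .$$
Hence
$$\Xi(t(1+s))/\Xi(t)=1+2\xi_1s+\xi_2s^2+2\xi_3s^3+4\textstyle\sum_{n\ge4}\xi_ns^n$$
with $\xi_n\in\Z_2\langle t,t^{-1}\rangle$, and
$$\xi_1\equiv1+t+t^{-1}\bmod2,\qquad\xi_2\equiv1+2t^{-1}\bmod4,\qquad
\xi_3\equiv t\bmod2 .$$
These give $t^2(\xi_1^2-\xi_2)\equiv(t-1)^4+2t^3\bmod4$. By Weierstrass
preparation, $\xi_1^2-\xi_2$ has a zero $t=1+\pi$, where $\pi$ satisfies an
Eisenstein quartic over $\Z_2$. Evaluate the $\xi_n$ at this point, choose
$\epsilon$ with $\epsilon^3=2/\xi_3$, and let $K=\Q_2(\pi,\epsilon)$ and
$\mu=(\xi_1-1)\epsilon$. The valuations are as stated, and \eqref{eqn:pi} holds
because $(1+\pi)^4\equiv1\bmod2$.

With $s=\epsilon y$, the expansion of $\Xi$ now lies in
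$(1+\xi_1\epsilon y)^2+4y^3+4\epsilon^4y^4\Of[[\epsilon y]]$. It can therefore be
written as $(1+\xi_1\epsilon y)^2(1+4y^3)(1+4\rho)$ with
$\rho\in2\epsilon y^4\Of+\epsilon^2y^5\Of[[\epsilon y]]$. We take
$$U=(1+\epsilon y)^m\Bigl(1+\frac{\mu y}{1+\epsilon y}\Bigr)(1+4y^3)\sqrt{1+4\rho}.$$
Since $\sqrt{1+4\rho}\in1+2\rho+2\rho^2\Z[[\rho]]$, the last three factors lie in
$1+\cI$. The last two are congruent to $1$ modulo $\epsilon^5$, which gives the
final assertion.
\end{proof}

\section{Hankel determinants modulo $2$}

From now on $d\ge8$ is a power of $2$. Let $\cA$ be the ring of power series in
$y$ over $\C_2$ with radius of convergence greater than $1$. We construct two
period functionals on $\cA$. Following a standard device of Dwork \cite{Dwork}, we
pull back solutions of a differential equation along a lift of Frobenius. We use
the lift $y\mapsto y^d$, whose degree is the dimension of $S$. Put
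$$J_d=y^3+y^6+y^{12}+\cdots+y^{3d/2},$$
and write $[y^n]\phi$ for the coefficient of $y^n$ in $\phi$.

\begin{lemma}\label{lemma:moments}
There are linear functionals $\lambda_1,\lambda_2$ on $\cA$, computable term by
term, with $\lambda_i(y^n)\in\Q_2$ and the following properties.
\begin{enumerate}
\item They vanish on $(1+4y^3)\psi'+6y^2\psi$ for every $\psi\in\cA$.
\item For all $n\ge0$ we have $\ord\lambda_i(y^n)\ge-\frac13-\frac{n+1}{3d}$.
\item For $0\le n\le2d+1$ we have, modulo $2\Z_2$,
$$\lambda_1(y^n)\equiv\delta_{n,d-1},\qquad
\lambda_2(y^n)\equiv\tfrac12\delta_{n,2d-1}+[y^{2d-1-n}]J_d .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta=\sqrt{(1+4y^{3d})/(1+4y^3)}=\sum\Theta_jy^j\in\Z[[y]]$. We have
$J_d^2+J_d=y^3+y^{3d}+2I$, with $I\in\Z[y]$ of degree at most $9d/4$. So
$$(1+2J_d)^2(1+4y^3)-(1+4y^{3d})=8(y^3+I)+16y^3(J_d^2+J_d).$$
On the disc $\ord(y)\ge-1/(3d)$ the right side has valuation greater than $2$.
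Hence $\Theta$ converges there, and $\Theta-1-2J_d$ has valuation greater than
$1$. In other words,
\begin{equation}\label{eqn:theta}
\ord\,[y^j](\Theta-1-2J_d)>1+j/(3d).
\end{equation}
In particular $\Theta\equiv1+2J_d\bmod4$, and $\ord(\Theta_j)\ge j/(3d)$ for all $j$.

Define $c_1=1$, $c_2=1/2$ and $c_{s+3}=-s\,c_s/(4s+6)$. For $i=1,2$ let
$\Psi_i(Y)=\sum c_sY^{-s}$, summed over the positive $s\equiv i\bmod3$. The
recursion says that $(1+4Y^3)\Psi_i'+6Y^2\Psi_i$ is a polynomial. A product of $n$
consecutive terms of a progression with difference $3$ is divisible by $n!$ in
$\Z_2$. So $\ord(c_s)\ge-O(\log s)$, and $\Psi_i$ converges for $|Y|>1$. It is also
clear that $\ord(c_s)\ge-(s-1)/3$ for $s\neq2$. Taking residues on a thin annulus
outside $|y|=1$, put
$$\lambda_i(\phi)=\Res\bigl(\phi\,\Theta\,\Psi_i(y^d)\,dy\bigr),\qquad
\text{so that}\qquad\lambda_i(y^n)=\sum_{s\equiv i\ (3)}c_s\Theta_{sd-1-n}.$$

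The function $\Lambda=\Theta\,\Psi_i(y^d)$ satisfies
$$(1+4y^3)\Lambda'+6y^2\Lambda=d\cdot y^{d-1}\,\Theta^{-1}
\bigl((1+4Y^3)\Psi_i'+6Y^2\Psi_i\bigr)\big|_{Y=y^d}\ \in\cA ,$$
and (1) follows on integrating by parts. Part (2) follows from the bounds
$\ord(c_s)\ge-(s+1)/3$ and $\ord(\Theta_j)\ge j/(3d)$. For (3), let $s\ge4$ and
$j=sd-1-n$. Then $j\ge(s-2)d-2>3d/2$, so \eqref{eqn:theta} gives
$$\ord(c_s\Theta_j)>-\frac{s-1}3+1+\frac{s-2}3-\frac2{3d}>0 .$$
Only the terms $s=1,2$ survive modulo $2$, and these are as stated.
\end{proof}

Put $\lambda_z=z\lambda_1+\lambda_2$, and let $H$ be the symmetric matrix
$(\lambda_z(y^{i+j}))_{0\le i,j<d}$. By Lemma~\ref{lemma:moments}(3), its entries
lie in $\Z_2[z]$, and the coefficient of $z$ reduces modulo $2$ to a permutation
matrix. So $H^{-1}$ has entries in $z^{-1}\Z_2[[z^{-1}]]$.

\begin{lemma}\label{lemma:corner}
The last three entries of the last column of $H^{-1}$, read upwards, are
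congruent to $z^{-d}$, $z^{-d/2}$ and $z^{-3d/4}$ modulo $2\Z_2[[z^{-1}]]$.
\end{lemma}

\begin{proof}
We work in $\F_2[z,y]$. For $n$ a power of $2$, consider the module of pairs $(Q,R)$
with
\begin{equation}\label{eqn:pade}
Q\cdot(zy^n+J_n)\equiv R\bmod y^{2n},
\end{equation}
where $J_1=0$. Since $J_{2n}(y)=y^3+J_n(y^2)$, the map
$$\Phi(Q,R)=\bigl(Q(y^2),\ R(y^2)+y^3Q(y^2)\bigr)$$
takes solutions for $n$ to solutions for $2n$. Starting from the solutions
$(Q_1,R_1)=(1,zy)$ and $(Q_2,R_2)=(y+z,z^2y^2)$, define
$$(Q_{2n},R_{2n})=(y+z^n)\,\Phi(Q_n,R_n)+\Phi^2(Q_{n/2},R_{n/2}).$$
The first component reads $Q_{2n}=(y+z^n)Q_n(y^2)+Q_{n/2}(y^4)$. By induction,
$$Q_n=y^{n-1}+z^{n/2}y^{n-2}+z^{n/4}y^{n-3}+\cdots\qquad(n\ge4),$$
where the dots denote terms of lower degree in $y$. We also have
$R_n=z^ny^n+\cdots$. Indeed, if this holds for $n$ and $n/2$, then
\begin{align*}
R_{2n}&=(y+z^n)(y^{2n+1}+z^ny^{2n}+z^{n/2}y^{2n-1}+\cdots)
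+(y^{2n+2}+z^{n/2}y^{2n}+\cdots)\\
&=z^{2n}y^{2n}+\cdots .
\end{align*}
By Lemma~\ref{lemma:moments}(3), the reduction of $H$ sends the coefficient vector
of a polynomial $Q$ to the vector whose $i$th entry is
$[y^{2d-1-i}]\,Q\cdot(zy^d+J_d)$. So by \eqref{eqn:pade} it sends that of $Q_d$ to
$(0,\dots,0,z^d)$. The last column of $H^{-1}$ is therefore the coefficient
vector of $z^{-d}Q_d$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{theorem:main}.}
Let $\eta$ be an odd differential on $\cD$. The function $\eta/(w\,d\sigma)$ is
meromorphic on $\cD$, with poles only above $\sigma=0,-4$. Its average
$\eta^\natural$ over $G_0$ is a function of $\sigma$, whose expansion in $y$ lies in
$\cA$. Define
$$\langle f,v\rangle_i=\lambda_i\bigl(U\cdot(fv)^\natural\bigr)\qquad
(f\in S,\ v\in V,\ i=1,2).$$

Suppose that $\eta$ is exact, and write $\eta=d(w\phi)$. Let $\bar\phi\in\cA$ be the
average of $\phi$, and put $\psi=U\bar\phi/(1+4y^3)$. Since
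$w'/w=U'/U-6y^2/(1+4y^3)$, the series $U\eta^\natural$ is a constant multiple of
$(1+4y^3)\psi'+6y^2\psi$. Lemmas~\ref{lemma:hecke} and \ref{lemma:moments}(1) now
give
\begin{equation}\label{eqn:adjoint}
\langle T_\ell f,v\rangle_i=\langle f,T'_\ell v\rangle_i\qquad(i=1,2).
\end{equation}

Because of the averaging, both pairings depend only on the projection of $v$ to
$V_0$, and
$$\langle P(x)f_0,\ Q(\sigma)v_0\rangle_i=\lambda_i\bigl(U\,P(x)\,Q(\sigma)\bigr).$$
Let $y_1$ be the affine function of $x$ such that $y_1=y+O(y^2)$. By
Lemma~\ref{lemma:series}, it is defined over $K$, and
$y_1/y\in1+2\epsilon y\Of[[2\epsilon y]]\subset1+\cI$. We use the bases $y_1^i$ for
the polynomials $P$ and $y^j$ for the polynomials $Q$. The determinant of
$z\langle\ ,\ \rangle_1+\langle\ ,\ \rangle_2$ is then
$$D(z)=\det\bigl(\lambda_z(Uy_1^iy^j)\bigr)_{0\le i,j<d}\ \in K[z].$$

\medskip

\emph{Claim.} If $m=\pm1$ and $\ord(z^{d/2})=-1/3$, then
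\begin{equation}\label{eqn:claim}
\frac{D(z)}{\det H}\equiv1+\frac{\epsilon^2}2z^{-d/2}+\frac\epsilon2z^{-d}
\bmod\epsilon\Of .
\end{equation}
If $m=0$ and $\ord(z^d)=-1/6$, then $D(z)/\det H\equiv1+\frac\mu2z^{-d}$ modulo the
maximal ideal of $\Of$.

\smallskip

\emph{Proof of claim.} Let $(L_1\mid L_2)$ be the matrix whose rows are the
coefficient sequences of the series $Uy_1^i$ for $i<d$, split after the first $d$
columns. The block $L_1$ is upper triangular and unipotent. Put
$$C=L_1^{-1}L_2,\qquad M=\bigl(\lambda_z(y^{d+j+l})\bigr)_{j\ge0,\ 0\le l<d}\cdot H^{-1}.$$
The matrix defining $D(z)$ is $L_1(1+CM)H$, so $D(z)/\det H=\det(1+CM)$. From here
on we number the rows of $C$ and the columns of $M$ \emph{backwards}, starting
from $0$. Thus the span of the $Uy_1^i$ has the basis
$y^{d-1-i}+\sum_{j\ge0}C_{ij}y^{d+j}$.

We first estimate $C$. Let $C^0$ be the matrix obtained in the same way from the
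series $(1+\epsilon y)^my^i$. It is zero if $m=0$. Its only nonzero entries are
$C^0_{i0}=-(-\epsilon)^{i+1}$ if $m=1$, and $C^0_{0j}=(-\epsilon)^{j+1}$ if $m=-1$.
Now $Uy_1^i\in y^i((1+\epsilon y)^m+\cI)$. Consider strictly upper triangular
matrices whose entries $n$ places above the diagonal satisfy \eqref{eqn:small}.
They are closed under products, and under multiplication by upper triangular
matrices whose entries $n$ places above the diagonal lie in $\epsilon^n\Of$.
Therefore
\begin{equation}\label{eqn:C}
\ord(C_{ij}-C^0_{ij})\ge\nu_{i+j+1}/3,\qquad\ord(C_{ij})\ge j/8 .
\end{equation}

We next estimate $M$. As $|z|>1$, the entries of $H^{-1}$ lie in $z^{-1}\Of$. So
Lemma~\ref{lemma:moments}(2) gives $\ord(M_{ji})\ge-1-j/(3d)$. Since the
$\lambda_i(y^n)$ have integral valuations, it even gives
\begin{equation}\label{eqn:M1}
\ord(M_{ji})\ge-1\qquad(j<3d).
\end{equation}
Lemmas~\ref{lemma:moments}(3) and \ref{lemma:corner} show that, modulo $\Of$,
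\begin{equation}\label{eqn:M2}
M_{00}\equiv\tfrac12z^{-d},\qquad M_{01}\equiv M_{10}\equiv\tfrac12z^{-d/2},\qquad
M_{02}\equiv M_{20}\equiv\tfrac12z^{-3d/4}.
\end{equation}

For any nonzero scalars $\delta_0,\delta_1,\dots$, we may replace $C$ and $M$ by
$\widetilde C_{ij}=C_{ij}/(\delta_i\delta_j)$ and
$\widetilde M_{ji}=\delta_j\delta_iM_{ji}$ without changing $\det(1+CM)$. In both
choices below the valuations of the $\delta_i$ differ by at most $2/3$. An index
$j\ge3d\ge24$ then contributes to $\widetilde C\widetilde M$ a term of valuation at
least
$$\frac j8-1-\frac j{3d}-\frac23\ \ge\ \frac j{12}-\frac53\ \ge\ \frac13 .$$
So modulo $\epsilon$ we may restrict to $j<3d$.

Suppose that $m=\pm1$. Take $\delta_i=\epsilon^{\alpha_i}\sqrt\epsilon$, where
$(\alpha_0,\alpha_1,\dots)=(0,1,1,2,2,2,\dots)$. Then $\widetilde M$ is integral, by
\eqref{eqn:M1} when $\alpha_i+\alpha_j\ge2$ and by \eqref{eqn:M2} otherwise. We
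have $\nu_{i+j+1}\ge2+\alpha_i+\alpha_j$ for all $i$ and $j$. So by \eqref{eqn:C},
the reduction of $\widetilde C$ modulo $\epsilon$ has just two nonzero entries, both
equal to $1$. They are at $(0,0)$ and at one of $(1,0)$, $(0,1)$. This matrix has a
single nonzero row or column, and hence
$$\det(1+\widetilde C\widetilde M)\equiv1+\operatorname{tr}(\widetilde C\widetilde M)
\equiv1+\epsilon M_{00}+\epsilon^2M_{01}\bmod\epsilon .$$
By \eqref{eqn:M2} this is \eqref{eqn:claim}.

Suppose that $m=0$. Take $\delta_0=\sqrt\mu$ and $\delta_i=2/\sqrt\mu$ for $i\ge1$;
these have valuations $5/12$ and $7/12$. Again $\widetilde M$ is integral. By the
last part of Lemma~\ref{lemma:disc}, $Uy_1^i\equiv y^i(1+\mu y)\bmod\mu\epsilon$.
So $C_{00}\equiv\mu\bmod\mu\epsilon$, and all other entries of $C$ have valuation at
least $7/6$. When $i,j\ge1$ they have valuation at least $4/3$, by \eqref{eqn:C}.
Thus, modulo the maximal ideal, the only nonzero entry of $\widetilde C$ is
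$\widetilde C_{00}\equiv1$, and the determinant is $1+\mu M_{00}$. This proves the
claim.

\medskip

For $|z|>1$, the ratio $\det H/z^d$ is a unit reducing to $1$. So on the circle
specified in the claim, $D(z)$ differs by less than $|z|^d$ from the polynomial
$$z^d+\tfrac12\epsilon^2z^{d/2}+\tfrac12\epsilon\quad(m=\pm1),\qquad
z^d+\tfrac12\mu\quad(m=0).$$
All $d$ roots of this polynomial lie on that circle. As $\deg D\le d$, it follows
that $D$ has degree exactly $d$, and that all its roots lie on the circle too.

In particular $\langle\ ,\ \rangle_1$ is a perfect pairing between $S\otimes\C_2$
and $V_0$. Define $\cL$ by
$$\langle\cL f,v\rangle_1=-\langle f,v\rangle_2\qquad\text{for all }v\in V .$$
Both pairings have matrices over $K$, so $\cL$ is an endomorphism of $S\otimes K$.
Its eigenvalues are the roots of $D$. By \eqref{eqn:adjoint},
$$\langle\cL T_\ell f,v\rangle_1=-\langle f,T'_\ell v\rangle_2
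=\langle\cL f,T'_\ell v\rangle_1=\langle T_\ell\cL f,v\rangle_1 ,$$
so $\cL$ commutes with $T_\ell$. Put $X=\pi/\epsilon$. When $m=0$ the proof is
complete.

When $m=\pm1$, let $z$ be a root of $D$, and consider the unit
$\zeta=\epsilon z^{d/2}$. In $\Of/\epsilon$ we have $2=\pi^2=0$, and
$\epsilon^3/2=1+\pi$ by \eqref{eqn:pi}. So \eqref{eqn:claim} becomes
$$\zeta^2+(1+\pi)\zeta+(1+\pi)\equiv0\bmod\epsilon .$$
This quadratic has unit discriminant, and its roots are $\omega+\omega^2\pi$, where
$\omega$ runs over the two primitive cube roots of unity. Hence
$z^{d/2}\equiv\omega/\epsilon+\omega^2X\bmod\Of$. Finally
$X^4\equiv1/\epsilon\bmod\Of$, by \eqref{eqn:pi}. \hfill$\square$

\medskip

The congruence in Theorem~\ref{theorem:main}(1) forces more ramification than is
visible in the valuation of $z$.

\begin{lemma}\label{lemma:roots}
Let $E/\Q_2$ be a finite extension containing $\omega$, and let $n$ be a power of
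$2$. Suppose that $z,X\in E$ satisfy $-1/12\le\ord(X)<0$ and
$z^n\equiv\omega X^4+\omega^2X\bmod\Of$. Then $E$ contains an element of valuation
$\ord(X)/n$.
\end{lemma}

\begin{proof}
All congruences are modulo $\Of$. Since $2X^4\in\Of$, the cross terms in the powers
below may be ignored, as may signs. The case $n=1$ is trivial. If $n=2$, then
$(z+\omega^2X^2)^2\equiv\omega^2X$. If $n\ge4$, put $X_1=\omega(z^{n/4}+\omega X)$. Then
$$X_1^4\equiv\omega(z^n+\omega X^4)\equiv X,\qquad
z^{n/4}=\omega^2X_1-\omega X\equiv\omega X_1^4+\omega^2X_1 .$$
So $\ord(X_1)=\ord(X)/4$, and the hypothesis holds for $n/4$ and $X_1$. We conclude
by induction.
\end{proof}

\noindent{\bf Proof of Theorems~\ref{theorem:maeda} and \ref{theorem:four}.}
Each space $S=S_k^\pm$ under consideration has dimension $d=2^{r-3}\ge8$. Let $F$ be
a newform in $S\otimes\overline{\Q}$, and let $\Q_2(F)\subset\C_2$ be the field
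generated by its coefficients. By multiplicity one, $F$ is an eigenvector of $\cL$.
Its eigenvalue $z$ lies in $K\cdot\Q_2(F)$, and so
$$[K(z):K]\ \le\ [\Q_2(F):\Q_2]\ \le\ [\Q(F):\Q]\ \le\ d .$$

Suppose that $k\equiv4,6\bmod8$. The unit $z^{d/2}/X^4$ reduces to $\omega$, whereas
$K$ has residue field $\F_2$. So $K(z)/K$ has even residue degree, and
$\omega\in K(z)$. By Lemma~\ref{lemma:roots}, its ramification index is at least
$d/2$. Hence $[K(z):K]\ge d$, and all three inequalities are equalities. This proves
Theorem~\ref{theorem:maeda}.

Suppose that $k\equiv0,2\bmod8$. Then $\ord(z)=-1/(6d)$, while $K$ has value group
$\frac1{12}\Z$, so $[K(z):K]\ge d/2$. This holds for every $F$. The newforms of each
root number therefore make up either one orbit of size $d$ or two of size $d/2$,
which proves Theorem~\ref{theorem:four}. \hfill$\square$

\end{document}
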